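\documentclass[11pt,reqno]{amsart}

\usepackage{amsfonts,amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\1}{{\bf 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\title[Van der Waals forces and optimal crystals]{Van der Waals forces and the existence of optimal crystals}
\author{Claude}
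\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that optimal crystals exist in many-body Schr\"odinger theory. For any prescribed nuclei in the unit cell, the ground state energy per cell attains its minimum over all three-dimensional lattices and all positions of the nuclei. The main step extends the universal van der Waals attraction of Lieb and Thirring from molecules to infinite systems: every periodic sheet or chain of atoms binds with copies of itself. We assume nothing about spectral gaps, degeneracies, multipoles or the decay of the electronic density.
\end{abstract}

\maketitle

\section{Introduction and main result}

Many solids consist of neutral pieces which are not joined by any chemical bond. Graphite is a stack of sheets, crystalline polyethylene is a bundle of chains, and solid argon is a packing of atoms. Their cohesion is attributed to van der Waals forces. For finitely many atoms these forces have been derived from the Schr\"odinger equation, and they guarantee that every neutral molecule has an optimal shape.

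In this paper we prove the corresponding statement for solids. The nuclei are classical point charges in a periodic arrangement. The electrons are described by the full many-body Coulomb Hamiltonian.

Let us state the problem precisely. We fix atomic numbers $z_1,\dots,z_M\in\{1,2,\dots\}$ and put $Z=\sum_k z_k$. A \emph{structure of rank} $d\in\{0,1,2,3\}$ is a collection $\cC=(\cL,b_1,\dots,b_M)$, where $\cL$ is a discrete subgroup of $\R^3$ of rank $d$ and the points $b_k\in\R^3$ are distinct modulo $\cL$. It has a nucleus of charge $z_k$ at each point of $b_k+\cL$. For $d=0,1,2,3$ we speak of a molecule, a chain, a sheet and a \emph{crystal}, respectively.

A finite system of nuclei and $N$ electrons has the Hamiltonian
\begin{equation}\label{eq:H}
H=-\sum_{j=1}^N\Delta_{x_j}+\sum_{\beta<\beta'}\frac{Q_\beta Q_{\beta'}}{|y_\beta-y_{\beta'}|}.
\end{equation}
The second sum runs over all particles, with positions $y_\beta$. We take $Q_\beta=1$ for an electron and $Q_\beta=-z_k$ for a nucleus. The electrons are fermions with $q\geq1$ spin states, the physical value being $q=2$.

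For a crystal $\cC$ we keep the nuclei in the ball $B_R$ and confine the electrons to $B_{R+1}$ by Dirichlet conditions. Let $E_R(\cC)$ be the ground state energy, minimized over $N$, and let $m_R=|B_R|/|\R^3/\cL|$ be the number of cells. The energy per cell is
\begin{equation}\label{def:e}
\boxed{e(\cC):=\lim_{R\to\infty}\frac{E_R(\cC)}{m_R}.}
\end{equation}
The existence of the thermodynamic limit for crystals is due to Fefferman~\cite{Fe} and to Hainzl, Lewin and Solovej~\cite{HLS}. With our conventions it also follows from Lemmas~\ref{lem:glue} and~\ref{lem:cut} below. We are interested in
\begin{equation}\label{def:estar}
\boxed{e_*:=\inf\big\{e(\cC)\ :\ \cC\text{ is a crystal with the nuclei }z_1,\dots,z_M\big\}.}
\end{equation}
Neither the volume nor the shape of the cell is prescribed. This is the problem which is solved approximately whenever a crystal structure at zero pressure is predicted from first principles.

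We first recall what is known for finite systems. London~\cite{Lo} predicted that two neutral atoms at a large distance $r$ have an interaction energy $-\sigma r^{-6}$. Morgan and Simon~\cite{MoS} identified the energy at dissociation and obtained an asymptotic series in $1/r$. Under neutrality and irreducibility assumptions, London's law was proved by Anapolitanos and Sigal~\cite{AS}; see also~\cite{A,BHHV}. Anapolitanos, Lewin and Roth~\cite{ALR} weakened the irreducibility assumption for two atoms, and obtained the leading order of the force in the non-degenerate case. Lieb and Thirring~\cite{LT} proved, with no such assumptions, that any two neutral molecules can be oriented so that their interaction energy is at most $-cr^{-6}$. This has the following consequence, for which we also refer to~\cite{Le}.

\begin{theorem}[Optimal molecules~\cite{MoS,LT}]\label{thm:old}
The ground state energy of a neutral molecule with the nuclei $z_1,\dots,z_M$ attains its minimum over the positions of the nuclei.
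\end{theorem}

The analogue of~\eqref{def:estar} in theories of Thomas-Fermi type was studied by Blanc and Le Bris~\cite{BLB,Bl}. There is a minimizer in the Thomas-Fermi-von Weizs\"acker model, and none in the Thomas-Fermi model. To our knowledge the problem has remained open for the Schr\"odinger equation; see~\cite{BL} for a review of related questions. Along a minimizing sequence the crystal could fall apart into sheets, chains or molecules, and the results above only concern the last possibility.

Let therefore $\cC$ be a structure of rank $d\leq2$. We write $x=(x_\parallel,x_\perp)$ with $x_\parallel$ in the span of $\cL$ and $x_\perp\in\R^{3-d}$. For large $D$ and $U\in O(3-d)$, let $\cC_{D,U}$ be the crystal obtained by repeating $\cC$ along the transverse lattice $DU\Z^{3-d}$. Its interaction energy is
\begin{equation}\label{def:W}
\boxed{W(D):=E(D)-E(\infty),\qquad E(D):=\inf_U e(\cC_{D,U}).}
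\end{equation}
Our first theorem extends the bound of Lieb and Thirring to chains and sheets. The second solves the existence problem for~\eqref{def:estar}.

\begin{theorem}[Attraction of sheets and chains]\label{thm:vdW}
Let $\cC$ be any structure of rank $d\leq2$. Then $E(\infty)=\lim_{D\to\infty}E(D)$ exists, and there are $c,D_0>0$ with the following property. If $d=0$ or $d=2$, then
\begin{equation}\label{eq:vdW}
W(D)\leq-\frac{c}{D^{6-d}(\log D)^2}
\end{equation}
for all $D\geq D_0$. If $d=1$, then for every $D\geq D_0$ the bound~\eqref{eq:vdW} holds for at least one of the two distances $D$ and $D^4$.
\end{theorem}

\begin{theorem}[Optimal crystals]\label{thm:main}
For all $z_1,\dots,z_M$ there exists a crystal $\cC$ with $e(\cC)=e_*$. Up to translations, every minimizing sequence has a subsequence which converges to such a crystal.
\end{theorem}

Convergence means that suitable bases of the lattices and suitable representatives of the $b_k$ converge.

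\begin{remark}[The exponents]\rm
The powers $D^{-4}$ for sheets and $D^{-5}$ for chains are those obtained by summing $r^{-6}$ over pairs of atoms. They are expected to be sharp for the dispersion energy of insulators. For conductors a slower decay is predicted~\cite{DWR}, so that no matching lower bound is expected in general. The logarithm and the exceptional distances for $d=1$ are presumably due to our method.
\end{remark}

\begin{remark}\rm
The number $M$ is arbitrary, but our estimates are not uniform in $M$. We do not prove that periodic arrangements are better than all others, which is the crystallization conjecture~\cite{BL}.
\end{remark}

\begin{remark}[Strategy]\rm
Because of the Pauli principle, we confine the electrons of each piece by a wall before we put the pieces together. For a molecule this costs exponentially little. For an infinite structure we have no positive lower bound on the ionization energy, and the localization error of a wall at distance $D$ could a priori be of order $D^{-2}$. This is far more than we can gain. In Section~\ref{sec:wall} we reduce the cost to $D^{d-13/2}$. The argument rests on a pointwise lower bound for the electrostatic potential, which is valid in every state and can therefore be used after conditioning on the position of an electron. In Section~\ref{sec:gain} we construct a correlated state whose gain is proportional to the number of cells. Both steps are carried out for a Yukawa potential of very long range, which is compared with the Coulomb potential in Section~\ref{sec:Yukawa}.
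\end{remark}

\subsection*{Notation}
The constants $c,C>0$ may depend on $q$, on $Z$, on a lower bound $\delta\leq1$ for the distances between the nuclei, on the fixed structures of rank $d\leq2$ under consideration, and on the exponent $\alpha$ introduced below. We write $C_\mu$ if a constant also depends on the Yukawa mass $\mu$. Quantum expectations are denoted by $\langle\cdot\rangle$, and $t_+=\max(t,0)$.

\section{The Yukawa approximation}\label{sec:Yukawa}

\subsection{Definitions and a priori bounds}
A \emph{state} is a density matrix $\Gamma$ on the fermionic Fock space which commutes with the number $\cN$ of electrons, involves boundedly many electrons, and has a finite kinetic energy $\langle\cT\rangle$. Its density is $\rho_\Gamma$. For a Lipschitz function $0\leq\chi\leq1$ there is a localized state with the $k$-particle density matrices $\chi^{\otimes k}\Gamma^{(k)}\chi^{\otimes k}$, see~\cite{HLS,Le2}. States which live in disjoint open sets can be multiplied, and no exchange terms arise.

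Let $Y_\mu(x)=e^{-\mu|x|}/|x|$ and let $H_\mu$ be the operator~\eqref{eq:H} with the interaction $Y_\mu$. We always take $0\leq\mu\leq1/2$. For $\mu<\mu'$ the function $Y_\mu-Y_{\mu'}$ is of positive type and equals $\mu'-\mu$ at the origin. As in~\cite{CLY}, this gives
\begin{equation}\label{eq:CY}
H\geq H_\mu-C\mu(\cN+m)
\end{equation}
for a system with $O(m)$ nuclei. Put $\hat\sigma=\sum_\beta Q_\beta\delta_{y_\beta}$ and
$$\cD=\frac12\iint(Y_\mu-Y_1)(x-y)\,d\hat\sigma(x)\,d\hat\sigma(y)\geq0,\qquad \cV=\sum_{i<j}Y_1(x_i-x_j).$$
The $Y_1$-potential of $\delta$-separated nuclei is bounded by $-\Delta/2+C$. Hence
\begin{equation}\label{eq:stab}
H_\mu\geq\tfrac12\cT+\cV+\cD-C(\cN+m).
\end{equation}
The Cauchy-Schwarz inequality in Fourier space gives
\begin{equation}\label{eq:test}
\Big|\int f\,d\hat\sigma\Big|^2\leq C\,\cD\int\big(|\Delta f|^2+|\nabla f|^2+\mu^2|f|^2\big).
\end{equation}
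A state of a system with $m$ cells is called \emph{regular} if $\langle\cN+\cT+\cV+\cD\rangle\leq Cm$. If $n_\square$ is the number of particles in a unit cube $\square$ of a grid, then a regular state satisfies
\begin{equation}\label{eq:local}
\sum_\square\langle n_\square^2\rangle+\Big\langle\sum_{\beta\neq\beta'}\frac{\1(|y_\beta-y_{\beta'}|\leq2)}{|y_\beta-y_{\beta'}|}\Big\rangle\leq Cm.
\end{equation}

Let now $\cC$ have rank $d$ and let $\mu>0$. For an integer $\Lambda$ we consider $H_\mu$ on $\Omega_\Lambda=\R^3/\Lambda\cL$, with periodized interactions. This system has $m=\Lambda^d$ cells. We always assume that $\Lambda$ is large, depending on all other parameters. Then \eqref{eq:stab}--\eqref{eq:local} remain valid. For $L\leq\infty$ we define
$$\cE^L_{\mu,\Lambda}(\cC,\nu)=\Lambda^{-d}\inf\big\{\tr H_\mu\Gamma\ :\ \tr\cN\Gamma=\nu\Lambda^d\big\},$$
where the electrons are confined to $\{|x_\perp|<L\}$ by Dirichlet conditions. We omit $\nu$ in the \emph{neutral} case, in which it equals the nuclear charge per cell. For $d=3$ the parameter $L$ plays no role, and for $d=0$ the same is true of $\Lambda$.

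By placing $z_k$ electrons with a radial density in a small ball around each nucleus, we see that the neutral energy is at most $C$. Neutral almost minimizers are therefore regular. As a function of $\nu\in[0,2Z]$ the energy is convex, continuous and bounded by $C_\mu$. In particular it is Lipschitz near the neutral value, uniformly in $\Lambda$. For $d\leq2$ and $L=\infty$ it is non-increasing, since electrons can be added far away.

\subsection{Adding an electron}
In the next lemma the system may contain finitely many additional electrons which are frozen at given points. The mean potential felt by an electron is $\phi=\phi_+-\phi_-$, where $\phi_+\geq0$ is generated by $\rho_\Gamma$ and by the frozen electrons, and $\phi_-\geq0$ by the nuclei.

\begin{lemma}\label{lem:insert}
Assume that the ball $B(y,s)$ is accessible to the electrons and contains no nucleus, and that $\mu s\leq1$. For every state $\Gamma$ there is a state $\Gamma'$ such that $\rho_{\Gamma'}-\rho_\Gamma$ is a probability density supported in $B(y,s)$ and
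\begin{equation}\label{eq:insert}
\tr H_\mu\Gamma'\leq\tr H_\mu\Gamma+\phi(y)+C\mu^2s^2\phi_+(y)+\frac{C}{s^2}\Big(1+\int_{B(y,s)}\rho_\Gamma\Big).
\end{equation}
\end{lemma}

\begin{proof}
We let a random walk look for an empty place. Put $y_0=y$ and choose $y_i$ uniformly in $B(y_{i-1},2^{-i-1}s)$. For $i\geq1$ the point $y_i$ lies in $B(y,s/2)$ and its law has a density bounded by $Cs^{-3}$. Let $a_i=8^{-i}s$. For a configuration $X$ of the quantum electrons, let $\vartheta_i(X)$ be the function of $\dist(y_i,X)$ which is $0$ below $a_i$, is $\pi/2$ above $2a_i$, and is linear in between. Define
$$F_i=\cos\vartheta_1\cdots\cos\vartheta_{i-1}\sin\vartheta_i.$$
For fixed $X$, the event $A_i=\{\dist(y_i,X)<2a_i\}$ has probability at most $C(a_i/s)^3|X\cap B(y,s)|$. In particular $\sum_iF_i^2=1$ almost surely.

Let $f_i$ be a normalized radial orbital in $H^1_0(B(y_i,a_i))$ with kinetic energy $O(a_i^{-2})$. With $a^*$ the creation operator, we put
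$$\Gamma'=\EE\sum_i a^*(f_i)F_i\Gamma F_i\,a(f_i).$$
There are no exchange terms, because $F_i$ vanishes when an electron is in $B(y_i,a_i)$. The distribution of the old electrons is unchanged. By the IMS formula the kinetic energy increases by at most the expectation of
$$\sum_i\big(|\nabla F_i|^2+Ca_i^{-2}F_i^2\big)\leq Cs^{-2}+C\sum_ia_i^{-2}\1_{A_i}.$$
This gives the last term in~\eqref{eq:insert}.

The mean of $Y_\mu(\cdot-x)$ over a sphere $\partial B(y',r)$ is
\begin{equation}\label{eq:Newton}
\frac{\sinh\mu r_<}{\mu r_<}\,\frac{e^{-\mu r_>}}{r_>},
\end{equation}
where $r_<$ and $r_>$ are the smaller and the larger of $r$ and $|x-y'|$. It is at most $e^{\mu^2r^2}Y_\mu(y'-x)$, and it is at least $Y_\mu(y'-x)$ if $|x-y'|>r$. For fixed $X$, the numbers $F_i^2$ define a randomized stopping time of the walk. The potential of the electrons along the walk is a non-negative supermartingale, up to factors whose product is at most $e^{\mu^2s^2}$. The potential of the nuclei is a bounded submartingale. By optional stopping, the potential energy of the new electron is at most $e^{\mu^2s^2}\phi_+(y)-\phi_-(y)$.
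\end{proof}

\subsection{From Yukawa to Coulomb}
We now cut a state along a random tiling and take the product of the pieces. This idea goes back to~\cite{GS,LLS}. We use a tiling by Poisson planes, because it produces exactly the Yukawa potential.

\begin{lemma}\label{lem:glue}
Let $\cC$ be a crystal whose lattice has a basis of vectors of length at most $D$, with $D\geq1$. Then, for small $\mu>0$,
\begin{equation}\label{eq:glue}
\limsup_{R\to\infty}\frac{E_R(\cC)}{m_R}\leq\liminf_{\Lambda\to\infty}\cE_{\mu,\Lambda}(\cC)+C\big(\mu^{2/3}+\mu D^4\big),
\end{equation}
where $C$ only depends on $q,Z,\delta$.
\end{lemma}

\begin{proof}
Given $R$, we take $\Lambda\gg R$ and a neutral almost minimizer $\Gamma$ on $\Omega_\Lambda$. By averaging we may assume that $\Gamma$ is invariant under $\cL$. Let $\sigma=\langle\hat\sigma\rangle$ and $\sigma^{(2)}=\langle\sum_{\beta\neq\beta'}Q_\beta Q_{\beta'}\delta_{y_\beta}\otimes\delta_{y_{\beta'}}\rangle$.

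Consider a Poisson process of planes $\{x\cdot\omega=p\}$ with intensity $2\mu\,d\omega\,dp$, where $d\omega$ is the uniform probability on the sphere. Put $a=\mu^{1/3}$ and
$$\theta(x)=\prod_{\text{planes}}\min\big(1,|x\cdot\omega-p|/a\big),\qquad \chi=\Theta_R\,\theta,$$
where $\Theta_R=\Theta(\cdot/R)$ with $\Theta\in C_c^\infty(B_1)$ and $0\leq\Theta\leq1$. The constant $\kappa=\EE\,\theta^2$ is $1-O(\mu a)$, and $\EE|\nabla\theta|^2\leq C\mu/a$. For each polyhedron $P$ of the tiling we localize $\Gamma$ with $\chi\1_P$, and we multiply these states. A nucleus at $b$ is kept with probability $\chi(b)^2$, independently of the others. We estimate the mean Coulomb energy of this random system.

If $\tau$ is the kinetic energy density of $\Gamma$, the kinetic energy is
$$\int\big(\chi^2\tau+\tfrac12\nabla\chi^2\cdot\nabla\rho_\Gamma+|\nabla\chi|^2\rho_\Gamma\big).$$
Its mean per cell exceeds that of $\Gamma$ by at most $C\mu/a+o(1)$ as $R\to\infty$. The mean potential energy is
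\begin{equation}\label{eq:k1k2}
\frac12\iint_{x\neq y}\Theta_R(x)^2\Theta_R(y)^2\Big(k_1(x-y)\,d\sigma^{(2)}+k_2(x-y)\,d\sigma\,d\sigma\Big).
\end{equation}
Here, with $r=|x-y|$, the functions $rk_1$ and $rk_2$ are the expectations of $\theta(x)^2\theta(y)^2$ on the event that $x,y$ are in the same polyhedron and on its complement.

These kernels are given by the exponential formula for Poisson processes. The mean number of planes which separate $x$ and $y$ is $\mu r$. A plane affects both factors $\theta(x)$, $\theta(y)$ only if $|\omega\cdot(x-y)|\leq2a$, and $\omega\cdot(x-y)$ is uniform on $[-r,r]$. For $r\geq2a$ we thus find
$$rk_1=\kappa\, e^{-\mu r}e^{c_1\mu a^2/r},\qquad r(k_1+k_2)=\kappa^2e^{c_2\mu a^2/r},$$
with absolute constants $c_1,c_2\in\R$. Moreover $rk_1=1+O(\mu a)$ for $r\leq2a$, and $0\leq k_2\leq\mu$ everywhere.

It follows that $|k_1-\kappa Y_\mu|$ is bounded by $C\mu a/r$ for $r\leq1$ and by $C\mu a^2e^{-\mu r}/r^2$ for $r\geq1$. By~\eqref{eq:local} we may replace $k_1$ by $\kappa Y_\mu$ at a cost $Ca^2$ per cell. The Yukawa potential energy of $\Gamma$ per cell is bounded in absolute value by $C$. Hence the first term of~\eqref{eq:k1k2}, divided by $m_R$, differs from it by at most $Ca^2+C\int_{B_1}(1-\Theta^4)+o(1)$.

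We split $k_2$ smoothly into a part supported in $\{r\leq2\}$, which contributes $O(\mu)$ per cell, and a part $k$ supported in $\{r\geq1\}$. The formulas above give $|\nabla^jk|\leq C\min(\mu,r^{-1})r^{-j}$ for $j\leq4$. The measure $\sigma$ is periodic with mean zero. Its Fourier series shows that $\sigma=\Delta^2S$ with $\|S\|_\infty\leq CD^4$. Integrating by parts, we get
$$\Big|\int k(x-y)\Theta_R(y)^2\,d\sigma(y)\Big|\leq C\mu D^4+o(1),$$
uniformly in $x$. Thus the second term of~\eqref{eq:k1k2} is at most $C\mu D^4+o(1)$ per cell.

It remains to restore the missing nuclei in $B_R$. If a nucleus of charge $z$ is missing at $b$, we apply Lemma~\ref{lem:insert} $z$ times in $B(b,\delta/2)$, with the Coulomb interaction, and we then add the nucleus. Since $\phi(b)$ increases at each step, the terms $\phi(b)$ in~\eqref{eq:insert} are compensated by the energy of the nucleus. Each missing nucleus therefore costs at most $C$. Their mean number per cell is at most $C\int_{B_1}(1-\kappa\Theta^2)+o(1)$. We conclude by letting $R\to\infty$ and then $\Theta\to1$.
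\end{proof}

\subsection{Sequences of crystals}
Let $\cC^1,\dots,\cC^p$ be structures with a common lattice $\cL$ of rank $d$, which together contain the nuclei $z_1,\dots,z_M$. We call $Z_i$ the nuclear charge per cell of $\cC^i$. A sequence of crystals $\cC_n$ \emph{splits} into $\cC^1,\dots,\cC^p$ if the following holds.
\begin{itemize}
\item The lattice of $\cC_n$ has a basis whose first $d$ vectors converge to a basis of $\cL$. We call $\cL_n'$ the lattice which they generate.
\item The crystal $\cC_n$ consists of structures $\cC_n^1,\dots,\cC_n^p$ with lattice $\cL_n'$ and of their translates by the integer combinations of the other basis vectors. We call all these structures the \emph{components}.
\item Up to a translation $\cC_n^i\to\cC^i$, and the smallest distance between two components tends to infinity.
\end{itemize}
For $d=3$ this means that $p=1$ and that $\cC_n$ converges up to translations.

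In the next lemma we read~\eqref{def:e} as a lower limit. Applied to a constant sequence and combined with Lemma~\ref{lem:glue}, the lemma then shows that the limit exists.

\begin{lemma}\label{lem:cut}
\textup{(i)} We have $e_*>-\infty$, and every sequence with $\sup_ne(\cC_n)<\infty$ has a subsequence which splits.

\textup{(ii)} Let $\cC_n$ split into $\cC^1,\dots,\cC^p$ and let $A=\liminf_n e(\cC_n)$. If $d\geq1$, then
\begin{equation}\label{eq:cut}
\limsup_{\Lambda\to\infty}\sum_{i=1}^p\cE^\infty_{\mu,\Lambda}(\cC^i)\leq A+C\mu\qquad\text{for all small }\mu>0.
\end{equation}
If $d=0$, the same holds with the sum replaced by the minimum of $\sum_i\cE^\infty_{\mu,\Lambda}(\cC^i,\nu_i)$ over $\nu_i\geq0$ with $\sum_i\nu_i=Z$.
\end{lemma}

\begin{proof}
Let $\Psi$ be a minimizer for $E_R(\cC)$ and $m=m_R$. Neutral radial atoms show that $E_R(\cC)\leq Cm$. By~\eqref{eq:test} with $\mu=0$ and a cut-off function on the scale $R$, the square of the total charge is at most $CR\,\cD$. Together with~\eqref{eq:stab}, this gives $N=Zm+O(R^2)$. For large $R$ the state $\Psi$ is thus regular, with a constant which only depends on $q,Z,\delta$.

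(i) Suppose that two nuclei are at distance $r$. Among the translates of this pair we can select $m/3-O(R^2)$ disjoint pairs in $B_R$. In each of them, with charges $z,z'$, we move both charges to the first position with probability $z/(z+z')$, and otherwise to the second. We do this independently for all selected pairs. The mean of the resulting Hamiltonian is $H$ minus the repulsion inside these pairs. Stability of matter~\cite{DL,LS} bounds each resulting Hamiltonian from below by $-C$ times the number of particles, with $C$ depending only on $q$ and on the largest charge. Hence $e(\cC)\geq(3r)^{-1}-C$, with $C$ depending only on $q$ and $Z$.

It follows that $e_*>-\infty$ and that the nuclei of $\cC_n$ are uniformly separated. Take Minkowski reduced bases, ordered by length. The normalized basis vectors have a determinant bounded away from zero. Along a subsequence, the first $d$ vectors converge and the others diverge. We may also assume that each distance from $b_k^n-b_l^n$ to the lattice either stays bounded or tends to infinity. The first alternative is an equivalence relation on $\{1,\dots,M\}$. Along a further subsequence, its classes provide the structures $\cC_n^i$.

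(ii) Take $\Psi$ for $\cC_n$ and use~\eqref{eq:CY}. Around each component we place tiles of the form
$$\{x_\parallel\in v+\Lambda v'+\Lambda P_n,\ |x_\perp|<\ell\},\qquad v'\in\cL_n'.$$
Here $P_n$ is a cell of $\cL_n'$, the coordinates are centered at the component, and $v\in\cL_n'/\Lambda\cL_n'$ and $\ell\in[\Lambda,2\Lambda]$ are uniformly random. For large $n$ all tiles are disjoint. In each tile we localize $\Psi$ with a smooth function $\chi$ which vanishes within distance $1$ of the boundary and equals $1$ beyond distance $2$. We discard the remaining electrons and the repulsion between different tiles. We then identify opposite faces, so that each tile becomes a subset of $\R^3/\Lambda\cL_n'$.

This produces three errors. The IMS error is at most $Cm/\Lambda$ on average. The second error is the attraction between a nucleus at $b$ and the electrons which are not kept in its tile. For that tile $\EE(1-\chi(x)^2)\leq C(1+|x-b|)/\Lambda$, so that this error is at most $C_\mu\langle\cN+\cT\rangle/\Lambda$. The third error is the repulsion across the identified faces. It is bounded by $C_\mu\sum_\square\langle n_\square^2\rangle e^{-\mu r_\square/2}$, where $r_\square$ is the distance from $\square$ to the faces. By~\eqref{eq:local} its average is at most $C_\mu m/\Lambda$.

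Only $O(R^2)$ tiles come within distance $1$ of $\partial B_R$. Their energies are bounded from below independently of $R$, and by~\eqref{eq:local} they contain $O(R^{5/2})$ electrons. We average the states of the other tiles of type $i$ in $B_R$, and we transport the result to $\Omega_\Lambda$ by a diffeomorphism which maps the nuclei of $\cC_n^i$ to those of $\cC^i$. This changes the energy by $o(1)$ as $n\to\infty$, since $\Lambda$ is fixed and the states are regular and live in a bounded set. If $\nu_i$ is the number of electrons per cell in the resulting state, we obtain
$$\sum_i\cE^\infty_{\mu,\Lambda}(\cC^i,\nu_i)\leq\frac{E_R(\cC_n)}{m}+C\mu+\frac{C_\mu}{\Lambda}+o(1),\qquad\sum_i\nu_i\leq Z+o(1),$$
where first $R\to\infty$ and then $n\to\infty$.

This proves the claim for $d=0$. For $d=3$ the tiles fill space, so that also $\nu_1\geq Z-C/\Lambda-o(1)$, and the claim follows. For $d=1,2$ the transverse dimension is at most two. Hence there are functions $f_n(x_\perp)\geq0$ which equal $1$ for $|x_\perp|\leq2\Lambda$, vanish beyond a third of the distance between the components, and satisfy $\int(|\nabla f_n|^2+|\Delta f_n|^2)\,dx_\perp\to0$. We sum them over the components of type $i$, cut off on the scale $R$, and use~\eqref{eq:test}. This gives $\nu_i\leq Z_i+o(1)$, and~\eqref{eq:cut} follows from the monotonicity in $\nu$.
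\end{proof}

\section{The cost of a wall}\label{sec:wall}

In this section $\cC$ is a fixed structure of rank $d\leq2$, with nuclear charge $Z$ per cell. We abbreviate $\cE^L=\cE^L_{\mu,\Lambda}(\cC)$.

\begin{proposition}\label{prop:wall}
Fix $0<\alpha<1/40$. For small $\mu$ and large $\Lambda$ there is a number $t=t(\mu,\Lambda)$ with the following property. For $\mu^{-\alpha}\leq L\leq\mu^{-1/40}$ we have
\begin{equation}\label{eq:wall}
\cE^L\leq\cE^\infty+CL^{d-13/2},
\end{equation}
except possibly when $d=1$ and $L^{-7/2}<t<L^{-3/2}$. In all cases $\cE^L\leq\cE^\infty+CL^{-2}$.
\end{proposition}

\subsection{Molecules}\label{sec:mol}
Let $d=0$. Let $I(N)$ be the Coulomb ground state energy with $N$ electrons and $\bar I$ its convex envelope. Zhislin's theorem states that $I(N)<I(N-1)$ for $1\leq N\leq Z$, see~\cite{Zh,Le2}. Hence the slopes of $\bar I$ on $(0,Z)$ are strictly negative.

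If $\bar I$ has a negative left derivative $-t$ at $\nu$, then $\bar I(\nu)$ is attained by mixing minimizers of $I(N)+tN$. These satisfy $N=0$ or $I(N)<I(N-1)$. By the HVZ theorem and~\cite{CT}, the value $\bar I(\nu)$ is then attained by a mixture of exponentially decaying eigenfunctions. This applies to $\nu=Z$. Since $0\leq Y_0-Y_\mu\leq\mu$, we find
\begin{equation}\label{eq:mol1}
\cE^L\leq\bar I(Z)+Ce^{-cL}+C\mu.
\end{equation}
Conversely, the Yukawa energy with $N$ electrons is at least $I(N)-C\mu(N+1)^2$. By comparison with hydrogen it is also at least $-CN^{1/3}$. It is therefore at least $I(N)-C\mu^{2/5}(N+1)$, which gives
\begin{equation}\label{eq:mol2}
\cE^\infty_{\mu,\Lambda}(\cC,\nu)\geq\bar I(\nu)-C\mu^{2/5}(\nu+1).
\end{equation}
This proves Proposition~\ref{prop:wall} for $d=0$.

\subsection{A lower bound on the potential}
From now on $d\in\{1,2\}$ and $L_0=\mu^{-1/10}$. All lengths $s,L$ below lie between $\mu^{-\alpha/2}$ and $L_0$. In particular $\mu s^2\leq s^{-2}$.

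With a wall at $L$, the Hamiltonian has compact resolvent and its lowest eigenvalue grows faster than linearly in $N$. Let $-t$ be a slope of the convex envelope of these eigenvalues at $N=Z\Lambda^d$. Then $\cE^L$ has a minimizer $\Gamma^L$ which is a mixture of real eigenfunctions, is invariant under $\cL$, and satisfies
\begin{equation}\label{def:K}
K:=H_\mu+t\cN-\Lambda^d(\cE^L+tZ)\geq0,\qquad K\Gamma^L=0.
\end{equation}

Let $g(x_\perp)=\int Y_\mu(x)\,dx_\parallel$, and let $j$ be the radial solution of $\Delta j=j$ in $\R^{3-d}$ with $j(0)=1$. As in~\eqref{eq:Newton}, the spherical means of translates of $g$ are $j(\mu r_<)g(r_>)$. By neutrality, the mean of the potential $\phi^L$ of $\Gamma^L$ over $\{|y_\perp|=s\}$ is at most $C(j(\mu s)-1)g(s)\leq C\mu s^2$. Since $\phi^L$ is periodic, every cell contains a point $y$ with
\begin{equation}\label{eq:goody}
|y_\perp|=s,\qquad\phi^L(y)\leq Cs^{-2}.
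\end{equation}

For a finite set $X$, let $K^X$ be the operator $K$ with additional electrons frozen at the points of $X$, including their contribution $t|X|$. To \emph{any} state $\Gamma$ inside the wall we associate
\begin{equation}\label{def:u}
\eps=\tr K^X\Gamma-\inf K^X\geq0,\qquad u(y)=\eps+t+\phi(y).
\end{equation}

\begin{lemma}\label{lem:potential}
We have $t\geq-CL^{-2}$. For all $X$ and $\Gamma$, and for $s\leq L/2$,
\begin{equation}\label{eq:potential}
u(y)\geq-Cs^{-2}\qquad\text{whenever }|y_\perp|\geq s.
\end{equation}
\end{lemma}

\begin{proof}
At a distance at least $1$ from the nuclei we have $\phi_-\leq C/\mu$. We first apply Lemma~\ref{lem:insert} to $\Gamma^L$, in a ball of radius $L/4$ around a point~\eqref{eq:goody} with $s=L/2$. This ball contains $O(L^2)$ electrons on average, so that $t\geq-C$. In general we therefore have $u\geq-C/\mu$ away from the nuclei, and $\phi_+\leq C/\mu$ at those of these points where $u\leq0$.

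Let $|y_\perp|=s$, and let $B(y',2r)\subset B(y,s/2)$ with $u(y')\leq0$. Lemma~\ref{lem:insert} and the variational principle for $K^X$ give
$$-u(y')\leq Cr^{-2}\Big(1+\int_{B(y',r)}\rho_\Gamma\Big).$$
By~\eqref{eq:Newton}, the mean of $u$ over $\partial B(y',2r)$ is at most $u(y')+C\mu r^2-cr^{-1}\int_{B(y',r)}\rho_\Gamma$. Combining the two bounds, we get
$$(-u(y'))_+\leq\frac{C}{r^2}+\frac Cr\sup_{B(y',2r)}(-u)_+.$$
We take $r=s/(4k)$ and iterate this $k$ times, starting from the bound $C/\mu\leq Cs^{2/\alpha}$. For $k\geq2+2/\alpha$ we obtain~\eqref{eq:potential} on $\{|y_\perp|=s\}$.

For $\Gamma=\Gamma^L$ and $X=\emptyset$, this and~\eqref{eq:goody} give $t\geq-CL^{-2}$. Finally, in $\{|y_\perp|>s\}$ we have
\begin{equation}\label{eq:PDE}
(\mu^2-\Delta)(u+Cs^{-2})\geq4\pi\rho_\Gamma+\mu^2(\eps+t_+)\geq0,
\end{equation}
and $u+Cs^{-2}$ has a non-negative limit at infinity. The minimum principle concludes the proof.
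\end{proof}

As a first consequence, a wall only costs $CL^{-2}$ for each electron that it affects.

\begin{lemma}\label{lem:cost}
For every neutral state $\Gamma$ on $\Omega_\Lambda$,
$$\Lambda^d\cE^L\leq\tr H_\mu\Gamma+CL^{-2}\int_{|x_\perp|\geq L/2}\rho_\Gamma.$$
\end{lemma}

\begin{proof}
By~\eqref{eq:potential} we have $\inf K^{X\cup\{y\}}\geq\inf K^X-CL^{-2}$ if $|y_\perp|\geq L/2$. By induction, $K^X\geq-CL^{-2}|X|$ for every finite set $X$ of such points. Choose $\chi_1^2+\chi_2^2=1$ with $\chi_1=1$ for $|x_\perp|\leq L/2$, $\chi_1=0$ for $|x_\perp|\geq L$, and $|\nabla\chi_i|\leq C/L$. We apply the IMS formula to each electron, drop the kinetic energy of the electrons which carry the factor $\chi_2$, and condition on their positions $X$. The bound on $K^X$ gives the result. The terms with $t$ cancel because $\Gamma$ is neutral.
\end{proof}

In particular $\cE^L\leq\cE^\infty+CL^{-2}$.

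\subsection{Conditioning on a remote electron}
We now fix the wall at $L_0$ and write $\Gamma=\Gamma^{L_0}$. The corresponding multiplier $t$ is the number in Proposition~\ref{prop:wall}. Let
$$n(s)=\Lambda^{-d}\int_{|x_\perp|\geq s}\rho_\Gamma.$$
By two applications of Lemma~\ref{lem:cost},
\begin{equation}\label{eq:reduce}
\cE^L\leq\cE^\infty+CL_0^{-2}+CL^{-2}n(L/2),
\end{equation}
and $L_0^{-2}\leq L^{-8}$ in the range of the proposition. It remains to bound $n$.

Let $s\leq L_0/3$. Let $F(x_1;x_2,\dots,x_N)$ be a real bounded Lipschitz function, given for every $N$, which is symmetric in $x_2,\dots,x_N$ and vanishes for $|x_{1,\perp}|<2s$. We freeze $x_1=x$ in $\cN F\Gamma F$ and sum over its spin. This gives $\pi(x)\Gamma_x$, where $\pi(x)\geq0$ and $\Gamma_x$ is a state of the other electrons. Let $\eps_x$ and $u_x$ be given by~\eqref{def:u} for $\Gamma_x$ and $X=\emptyset$. As in proofs of exponential decay, or in~\cite{Li}, we use $K\Gamma=0$ and drop the kinetic energy of the first electron. This gives
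$$\int\pi(x)\,u_x(x)\,dx\leq\langle\cN|\nabla F|^2\rangle.$$

Let $G$ be the Dirichlet Green function of $(\mu^2-\Delta)/4\pi$ in $\{|x_\perp|>s\}\subset\R^3$, and let $h(x)=1-g(x_\perp)/g(s)$. By Lemma~\ref{lem:potential}, the function $u_x+Cs^{-2}$ is a non-negative supersolution in this domain. It therefore dominates the Green potential of the right side of~\eqref{eq:PDE}. We arrive at
\begin{multline}\label{eq:key}
\int\pi(x)\Big(h(x)(\eps_x+t_+)+\int G(x,x')\rho_{\Gamma_x}(x')\,dx'\Big)dx\\
\leq\langle\cN|\nabla F|^2\rangle+Cs^{-2}\int\pi.
\end{multline}

We need lower bounds on $G$ and $h$. Let $3s\leq\ell\leq L_0$ and consider the box
$$\mathcal B=\{2s\leq|x_\perp|\leq2\ell,\ |x_\parallel|\leq2\ell\}.$$
For $d=2$ we take the part on one side of the sheet, and we treat the two sides separately. We claim that $G\geq1/G_*$ on $\mathcal B\times\mathcal B$, where
\begin{equation}\label{eq:Green}
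G_*=C\ell^3s^{-2}\quad(d=2),\qquad G_*=C\ell(\log s)^2\quad(d=1).
\end{equation}
For $d=2$ this follows from the method of images. For $d=1$ put $\ell'=3\ell$. The function
$$w(x)=\log\frac{|x_\perp|}{s}\,\Big(1+\frac{|x_\perp|^2-x_\parallel^2}{\ell'^2}\Big)$$
satisfies $\Delta w\geq\mu^2w$ in $\{s<|x_\perp|<\ell',\ |x_\parallel|<2\ell'\}$. On the boundary it is non-positive, except on $\{|x_\perp|=\ell'\}$, where it is at most $C\log s$. We compare with translates of $w$. This shows that a non-negative supersolution is, on $\mathcal B$, at least $c/\log s$ times its infimum over $\{|x_\perp|=\ell',\ |x_\parallel|\leq3\ell'\}$. We apply this to both variables of $G$. On the latter set $G\geq c/\ell$, by scaling and by monotonicity in the domain and in $\mu$. This proves~\eqref{eq:Green}.

For $d=1$ we have $g(r)=2K_0(\mu r)$, with $K_0$ the modified Bessel function. Its logarithmic behavior at the origin gives
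\begin{equation}\label{eq:h}
h(x)\geq c/\log s\qquad\text{for }|x_\perp|\geq2s.
\end{equation}

Let $0\leq\chi\leq1$ be supported in $\mathcal B$, with $|\nabla\chi|\leq C/s$ and $\chi=1$ where $3s\leq|x_\perp|\leq\ell$ and $|x_\parallel|\leq\ell$. Put
$$\hat n=\sum_j\chi(x_j)^2,\qquad P=\Big\langle\frac{\hat n}{1+\hat n}\Big\rangle.$$
Expanding $\hat n(1+\hat n)$, we see that $\hat n\leq2\hat n/(1+\hat n)+\sum_{i\neq j}\chi(x_i)^2\chi(x_j)^2$. By~\eqref{eq:key} with $F=\chi(x_1)$, the expectation of the last sum is at most $CG_*s^{-2}\ell^dn(s)$. Since $\rho_\Gamma$ is periodic, we obtain
\begin{equation}\label{eq:recursion0}
n(3s)\leq n(\ell)+C\ell^{-d}P+CG_*s^{-2}n(s).
\end{equation}
For sheets it is enough to use $P\leq1$. For chains we need the following improvement. Its content is that a remote electron can be removed at a very small cost. If this happened too often, the resulting state would attract an electron strongly enough to contradict Lemma~\ref{lem:potential}.

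\begin{lemma}\label{lem:chain}
For $d=1$ we have $P/\ell\leq C\big(t_++\ell^{-2}+\ell s^{-2}n(s)\log s\big)$.
\end{lemma}

\begin{proof}
Let $F_0=(1+\hat n)^{-1/2}$ and $F_j=\chi(x_j)F_0$ for $j\geq1$. Then
$$\sum_{j\geq0}F_j^2=1,\qquad\sum_{j\geq0}|\nabla F_j|^2\leq\sum_{j\geq1}|\nabla\chi(x_j)|^2.$$
Define $\pi$ and $\Gamma_x$ with $F=F_1$, so that $\int\pi=P$. The state
$$\Gamma'=F_0\Gamma F_0+\int\pi(x)\Gamma_x\,dx$$
has the density $\rho_\Gamma-\pi$. By~\eqref{eq:key} and~\eqref{eq:h},
$$\tr K\Gamma'=\langle|\nabla F_0|^2\rangle+\int\pi(x)\eps_x\,dx\leq C\ell s^{-2}n(s)\log s.$$
By~\eqref{eq:goody} there is a point $y$ with $|y_\perp|=\ell/2$, $|y_\parallel|\leq\ell$ and $\phi^{L_0}(y)\leq C\ell^{-2}$. The potential of $\Gamma'$ at $y$ is at most $C\ell^{-2}-cP/\ell$. Lemma~\ref{lem:potential}, applied to $\Gamma'$, gives
$$-C\ell^{-2}\leq\tr K\Gamma'+t+C\ell^{-2}-cP/\ell,$$
which is the claim.
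\end{proof}

\subsection{Conclusion of the proof of Proposition~\ref{prop:wall}}
We choose
\begin{align*}
\ell&=\min(s^{5/4},L_0),& \omega(s)&=s^{-5/2}+L_0^{-2}&&\text{if }d=2,\\
\ell&=\min(s^{7/4},L_0),& \omega(s)&=s^{-7/2}+L_0^{-2}+t_+&&\text{if }d=1.
\end{align*}
Then \eqref{eq:Green}, \eqref{eq:recursion0} and Lemma~\ref{lem:chain} give
$$n(3s)\leq n(s^{5/4})+C\omega(s)+Cs^{-1/5}n(s).$$
Here we used that $n$ vanishes from $L_0$ on. We apply this bound at $s/3,s/9,\dots,s/3^{20}$ and use $n\leq Z$. The result is $n(s)\leq Cn(s^{6/5})+C\omega(s)$. Starting from $s=L/2$, a bounded number of iterations leads beyond $L_0$. Therefore
$$n(L/2)\leq C\omega(L).$$
With~\eqref{eq:reduce}, this proves~\eqref{eq:wall} for $d=2$, and for $d=1$ if $t\leq L^{-7/2}$.

Suppose finally that $d=1$ and $t\geq L^{-3/2}$. In~\eqref{eq:key} we take for $F$ a function of $|x_{1,\perp}|$ which vanishes below $2s$ and equals $1$ above $3s$. By~\eqref{eq:h},
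$$t\,n(3s)\leq Cs^{-2}n(s)\log s.$$
Applying this at $s=3^{-k}L/2$ for $k=1,\dots,8$, we get $n(L/2)\leq CL^{-7/2}$. Again~\eqref{eq:wall} follows.\qed

\section{The van der Waals energy}\label{sec:gain}

Let $\cC^1,\dots,\cC^p$ have a common lattice $\cL$ of rank $d\leq2$, and let $\mathbf e$ be the first basis vector of $\R^{3-d}$. We call $\cC_{D,U}$ the crystal made of the translates of $\cC^i$ by the vectors of $DU((i-1)\mathbf e+p\Z^{3-d})$, for $i=1,\dots,p$. For $p=1$ this is the crystal of Theorem~\ref{thm:vdW}. We denote by $dU$ the Haar probability on $O(3-d)$.

\begin{proposition}\label{prop:gain}
Let $\mu$ be small, $\mu^{-\alpha}\leq D\leq\mu^{-1/40}$, and let $\Lambda$ be large and even. Then
$$\int\cE_{\mu,\Lambda}(\cC_{D,U})\,dU\leq\sum_{i=1}^p\cE^{D/10}_{\mu,\Lambda}(\cC^i)-\frac{c}{D^{6-d}(\log D)^2}.$$
\end{proposition}

\subsection{The uncorrelated state}
The torus of $\cC_{D,U}$ contains $\Lambda^{3-d}$ copies of each $\cC^i$. We put every copy in the state $\Gamma^{L}$ of~\eqref{def:K}, with $L=D/10$. This state exists for $d=0$ as well. The product of these states is neutral. By periodicity and~\eqref{eq:local}, it satisfies $\langle n_\square^2\rangle\leq C$ for every unit cube. Its energy per cell is $\sum_i\cE^L_{\mu,\Lambda}(\cC^i)$ plus the interaction between the mean charges of different copies, up to an error which vanishes as $\Lambda\to\infty$.

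We expand the mean charges in Fourier series in $x_\parallel$. The non-zero modes contribute $O(e^{-cD})$. Let $\sigma_i$ be the mean charge of a cell of $\cC^i$, integrated over $x_\parallel$. It has total mass zero and a dipole moment $p_i=O(D)$. Consider copies of $\cC^i$ and $\cC^{k}$ which are shifted by $Uv$. Up to a fixed positive factor, the average over $U$ of the interaction of their zero modes is
$$g(v)\iint j(\mu|x-x'|)\,d\sigma_i(x)\,d\sigma_{k}(x')=g(v)\Big(-\frac{\mu^2\,p_i\cdot p_{k}}{3-d}+O(\mu^4D^4)\Big),$$
with $g$ and $j$ as in Section~\ref{sec:wall}. We have $\int g=4\pi/\mu^2$ and $\int|\nabla g|\leq C/\mu$. For each pair $i,k$, the sum over the admissible $v\neq0$ therefore satisfies
$$\mu^2\sum_vg(v)=4\pi(pD)^{d-3}+O(\mu).$$
The main terms add up to a negative multiple of $|\sum_ip_i|^2$. On average, the interaction per cell is thus at most $C\mu D^2+Ce^{-cD}$, which is negligible.

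It suffices now to lower the energy per cell by $cD^{d-6}(\log D)^{-2}$, for a set of $U$ of probability at least $1/2$. As in~\cite{LT}, we do this by correlating dipoles. To get an extensive gain, we displace the electrons of some copies according to the instantaneous field of the others.

\subsection{Deformations}
Let $\rho$ be the density of the chosen state of $\cC^1$. It has a mass at least $c$ in a fixed bounded set. For $d=1,2$ this follows from regularity and~\eqref{eq:test}, with a fixed compactly supported function of $x_\perp$ which equals $1$ on the nuclei and has small Dirichlet integrals. For $d=0$ it follows from~\eqref{eq:mol1} and $\bar I(Z_1)<I(0)$, since the kinetic energy is bounded.

Moreover $\rho$ and $|\nabla\sqrt\rho|^2$ have bounded integrals over $\R^3/\cL$. The periodic densities with these properties form a compact subset of $L^1_{\rm loc}$ which contains no constant. Hence there is a smooth function $f$, radial about the center of a small ball $B$ and supported in it, such that $B$ stays away from the nuclei and
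\begin{equation}\label{eq:dipole}
\mathbf p=\int\rho\,\xi\quad\text{satisfies}\quad|\mathbf p|\geq c,\qquad\text{where }\xi=\nabla f.
\end{equation}
By compactness $f$ can be taken from a finite list which does not depend on $\mu,\Lambda,D$. The translates of $B$ and $\xi$ by the lattice vectors $a$ of $\cC_{D,U}$ are denoted by $B_a$ and $\xi_a$. We take $B$ so small that the $B_a$ are at distance at least $c$ from each other. We keep the notation $\rho$ for the density on all copies of $\cC^1$.

We call \emph{active} the copies of $\cC^1$ whose index in $\Z^{3-d}$ has an even first coordinate. All other copies are \emph{passive}. For small parameters $\eta=(\eta_a)$, indexed by the active balls, let
$$T_\eta(x)=x+\sum_a\eta_a\xi_a(x).$$
Let $\cU_\eta$ be the real unitary operator which moves every active electron by $T_\eta$. We freeze the passive electrons at $X$ and call $\mathcal G(\eta,X)$ the energy of the deformed active state, including its interaction with all passive particles. We claim that
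\begin{equation}\label{eq:Taylor}
\mathcal G(\eta,X)\leq\mathcal G(0,X)+\sum_a\eta_a\cF_a(X)+\sum_a\eta_a^2\cQ_a(X),\qquad\langle\cQ_a\rangle\leq C\log D,
\end{equation}
where $\cF_a=\partial_{\eta_a}\mathcal G(0,\cdot)$ and $\cQ_a\geq0$.

Indeed, after a change of variables the kinetic energy in $B_a$ is a smooth function of $\eta_a$, with a second derivative bounded by $C\int_{B_a}(\tau+\rho)\leq C$. If two particles are at distance $r$, their relative displacement is at most $C\min(1,r)$ times the sum of the $|\eta_a|$ of the balls which contain them. The Taylor remainder of the potential energy is thus bounded by the expectation of
$$C\sum_a\eta_a^2\sum_{y_\beta\in B_a}\ \sum_{\beta'\neq\beta}\min(r^{-1},r^{-3})\,e^{-\mu r/2},\qquad r=|y_\beta-y_{\beta'}|.$$
By~\eqref{eq:local} and $\langle n_\square^2\rangle\leq C$, the mean of the coefficient of $\eta_a^2$ is at most $C\log(1/\mu)\leq C\log D$. This proves~\eqref{eq:Taylor}. We also note that
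\begin{equation}\label{eq:force}
\cF_a(X)=\text{const}+\sum_{x'\in X}\varphi_a(x'),\qquad\varphi_a(x')=\int\rho(x)\,\xi_a(x)\cdot\nabla Y_\mu(x-x')\,dx.
\end{equation}

The generator of the deformation by a vector field $\zeta$ is
$$A_\zeta=\sum_j\big(\zeta(x_j)\cdot\nabla_j+\tfrac12\operatorname{div}\zeta(x_j)\big).$$
The next lemma bounds its fluctuations without any information on the decay of correlations. It uses the classical sum rules for the first and the third moment.

\begin{lemma}\label{lem:sumrule}
Let $\zeta=\sum_aw_a\zeta_a$, where $w_a\in\R$ and the $\zeta_a$ are smooth radial vector fields supported in $B_a$ and bounded in $C^3$. In the uncorrelated state,
$$\langle A_\zeta^*A_\zeta\rangle\leq C(\log D)^{1/2}\sum_aw_a^2.$$
\end{lemma}

\begin{proof}
Cross terms between different copies vanish, because $A_\zeta$ is real and antisymmetric. Consider one copy, and an eigenfunction $\Psi$ in its state, so that $K\Psi=0$. A radial field is a gradient. Hence $\zeta=\nabla\psi$ with $\psi$ supported in the balls, and $A_\zeta\Psi=-\frac12K\hat\psi\Psi$ for $\hat\psi=\sum_j\psi(x_j)$. We have $\langle\hat\psi\Psi,K\hat\psi\Psi\rangle=\int\rho_\Psi|\zeta|^2$. The Cauchy-Schwarz inequality for $K\geq0$ gives
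$$\|A_\zeta\Psi\|^2\leq\frac12\Big(\int\rho_\Psi|\zeta|^2\Big)^{1/2}\langle A_\zeta\Psi,KA_\zeta\Psi\rangle^{1/2}.$$
Let $\Psi_\lambda$ be the deformation of $\Psi$ by $x\mapsto x+\lambda\zeta(x)$. Then $(\Psi-\Psi_\lambda)/\lambda\to A_\zeta\Psi$ in $L^2$. Since $K\Psi=0$ and the form of $K$ is closed,
$$\langle A_\zeta\Psi,KA_\zeta\Psi\rangle\leq\liminf_{\lambda\to0}\lambda^{-2}\langle\Psi_\lambda,K\Psi_\lambda\rangle.$$
We average over $\Psi$ and apply the proof of~\eqref{eq:Taylor} to the isolated copy. The linear term vanishes by minimality. The average of the right side is therefore at most $C\log D\sum_aw_a^2$. Since $\int\rho|\zeta|^2\leq C\sum_aw_a^2$, the lemma follows.
\end{proof}

\subsection{The correlated state}
Put $\gamma=D^{(d-6)/2}$ and, for $0<\lambda\leq1$,
$$\vartheta_a(X)=\tanh\big(\cF_a(X)/\gamma\big),\qquad\eta_a(X)=-\lambda\gamma\,\vartheta_a(X).$$
The uncorrelated state is a mixture of products $\Psi\otimes\Psi'$ of real active and passive wave functions. We replace each of them by
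$$\big(\cU_{\eta(X)}\Psi\big)\,\Psi'(X).$$
The copies still live in disjoint regions, so that antisymmetrization does not change the energy.

Since $\cU_\eta\Psi$ is real and normalized, the kinetic energy of a passive electron at $x'$ increases by exactly $\|\nabla_{x'}\cU_{\eta(X)}\Psi\|^2$. The derivative of $\cU_\eta$ in a direction $(w_a)$ is $-\cU_\eta A_\zeta$, with $\zeta=\sum_aw_a(\nabla T_\eta)^{-1}\xi_a$. These fields are radial, and Lemma~\ref{lem:sumrule} applies. By~\eqref{eq:force} we have $|\nabla_{x'}\eta_a|\leq C\lambda\dist(x',B_a)^{-3}$, and
$$\Big\langle\sum_{x'\in X}\dist(x',B_a)^{-6}\Big\rangle\leq CD^{d-6}=C\gamma^2.$$
We now use~\eqref{eq:Taylor} and $x\tanh x\geq\tanh^2x$. The total energy changes by at most
\begin{equation}\label{eq:change}
\sum_{a\text{ active}}\Big(-\lambda\gamma^2\langle\vartheta_a^2\rangle+C\lambda^2\gamma^2\log D\Big).
\end{equation}

It remains to bound $\langle\vartheta_a^2\rangle$ from below, which is an uncertainty principle. Let $v=pDU\mathbf e$ and consider the balls $B_{a'}$ with $a'-a-v\in\cL$ and $|a'-a-v|\leq D$. They belong to a passive copy of $\cC^1$. With $x=a'-a$, we have
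$$J_{a'}:=\int\rho\,\xi_{a'}\cdot\nabla\varphi_a=\frac{|\mathbf p|^2|x|^2-3(\mathbf p\cdot x)^2}{|x|^5}+O(D^{-4}).$$
The numerator vanishes on a circular cone, and such a cone contains no line which misses the origin. By~\eqref{eq:dipole} and compactness, we therefore have
\begin{equation}\label{eq:J}
\sum_{a'}|J_{a'}|\geq cD^{d-3}
\end{equation}
for all $U$ if $d\geq1$. If $d=0$, this holds for a set of $U$ of probability at least $1/2$.

For such $U$ let $\zeta=\sum_{a'}\operatorname{sgn}(J_{a'})\xi_{a'}$ and $S=\sum_{x'\in X}\zeta(x')\cdot\nabla\varphi_a(x')$. Then $\langle S\rangle\geq cD^{d-3}$ and $\langle S^2\rangle^{1/2}\leq CD^{d-3}$. Moreover
$$S(1-\vartheta_a^2)=\gamma\,[A_\zeta,\vartheta_a].$$
Lemma~\ref{lem:sumrule} and the identity $\gamma D^{d/2}=D^{d-3}$ give
$$cD^{d-3}\leq\langle S\vartheta_a^2\rangle+2\gamma\langle A_\zeta^*A_\zeta\rangle^{1/2}\langle\vartheta_a^2\rangle^{1/2}\leq CD^{d-3}(\log D)^{1/4}\langle\vartheta_a^2\rangle^{1/2}.$$
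Thus $\langle\vartheta_a^2\rangle\geq c(\log D)^{-1/2}$. We take for $\lambda$ a small multiple of $(\log D)^{-3/2}$. Each term of~\eqref{eq:change} is then at most $-c\gamma^2(\log D)^{-2}$. There is one active ball for every two cells, and Proposition~\ref{prop:gain} is proved.\qed

\section{Proof of Theorems~\ref{thm:vdW} and~\ref{thm:main}}

We first combine the previous results. Let $\cC^1,\dots,\cC^p$ have a common lattice of rank $d\leq2$, and let $A$ be any number for which~\eqref{eq:cut} holds. For small $\mu$ we put
$$D_k=\mu^{-4^{-k}/10},\qquad k=1,\dots,p+1,$$
and we take $\alpha=4^{-p-2}/10$. We claim that
\begin{equation}\label{eq:final}
\inf_Ue(\cC_{D,U})\leq A-\frac{c}{D^{6-d}(\log D)^2}
\end{equation}
for $D=D_1$ if $d\neq1$, and for at least one $D\in\{D_1,\dots,D_{p+1}\}$ if $d=1$.

Indeed, the intervals $(L^{-7/2},L^{-3/2})$ with $L=D_k/10$ are disjoint. Each of the $p$ structures therefore excludes at most one $k$ in Proposition~\ref{prop:wall}. Hence there is a $k$ for which~\eqref{eq:wall} holds for all the structures and for infinitely many even $\Lambda$. For $D=D_k$ and these $\Lambda$, Proposition~\ref{prop:gain} gives
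$$\int\cE_{\mu,\Lambda}(\cC_{D,U})\,dU\leq\sum_i\cE^\infty_{\mu,\Lambda}(\cC^i)+CD^{d-13/2}-\frac{c}{D^{6-d}(\log D)^2}.$$
We let $\Lambda\to\infty$ and use Fatou's lemma, \eqref{eq:glue} and~\eqref{eq:cut}. The additional errors are $O(\mu^{2/3}+\mu D^4)$, and $\mu\leq D^{-40}$. This proves~\eqref{eq:final}.

\subsection{Proof of Theorem~\ref{thm:vdW}}
Let $A=\liminf_{D\to\infty}E(D)$ and choose $D_n\to\infty$ and $U_n$ with $e(\cC_{D_n,U_n})\to A$. This sequence splits into the single structure $\cC$, so that~\eqref{eq:cut} holds with $p=1$. If we use the last statement of Proposition~\ref{prop:wall} instead of~\eqref{eq:wall}, the argument above gives $E(D)\leq A+CD^{-2}$ for all large $D$. Thus $E(\infty)$ exists and equals $A$. The bound~\eqref{eq:vdW} is now~\eqref{eq:final}, since $D_1=D_2^4$ and $\mu$ is arbitrary.\qed

\subsection{Proof of Theorem~\ref{thm:main}}
By Lemma~\ref{lem:cut}, every minimizing sequence has a subsequence which splits into structures $\cC^1,\dots,\cC^p$ of some rank $d$. If $d=1$ or $d=2$, then~\eqref{eq:cut} holds with $A=e_*$. The crystals $\cC_{D,U}$ have the nuclei $z_1,\dots,z_M$ in their unit cell, so that~\eqref{eq:final} contradicts the definition of $e_*$.

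If $d=0$, the pieces may be charged, and we argue as for Theorem~\ref{thm:old}. Let $\bar I_i$ be the convex envelope of Section~\ref{sec:mol} for $\cC^i$. Lemma~\ref{lem:cut} and~\eqref{eq:mol2} give
$$e_*\geq\min\Big\{\sum_i\bar I_i(\nu_i)\ :\ \nu_i\geq0,\ \sum_i\nu_i=Z\Big\}.$$
If the minimum is attained at $\nu_i=Z_i$, then~\eqref{eq:mol1} shows that~\eqref{eq:cut} holds with $A=e_*$, and we get the same contradiction.

Otherwise a minimizer has $\nu_k<Z_k$ for some $k$. The right derivative of $\bar I_k$ at $\nu_k$ is then negative. By minimality, so is the left derivative of $\bar I_i$ at every $\nu_i>0$. All values $\bar I_i(\nu_i)$ are therefore attained by exponentially decaying states. We rotate the $p$ molecules independently at random, and we place them in a random order at $p$ fixed distinct points, dilated by a large factor $r$. By Newton's theorem their mean interaction is, up to exponentially small errors, a positive multiple of
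$$\frac1r\sum_{i\neq l}(\nu_i-Z_i)(\nu_l-Z_l)=-\frac1r\sum_i(\nu_i-Z_i)^2<0.$$
Hence there is a single molecule with the nuclei $z_1,\dots,z_M$ for which $\bar I(Z)<e_*$. By~\eqref{eq:mol1} it satisfies~\eqref{eq:cut} with $p=1$ and $A=e_*$, which is again a contradiction.

We conclude that $d=3$. The subsequence then converges, up to translations, to a crystal $\cC$. By~\eqref{eq:glue} and~\eqref{eq:cut} we have $e(\cC)\leq e_*+O(\mu^{2/3})$ for all small $\mu$. Thus $e(\cC)=e_*$.\qed

\begin{thebibliography}{BaHaHuVu}

\bibitem[An]{A} I. Anapolitanos: Remainder estimates for the long range behavior of the van der Waals interaction energy. \textit{Ann. Henri Poincar\'e} \textbf{17}, 1209--1261 (2016).

\bibitem[AnLeRo]{ALR} I. Anapolitanos, M. Lewin, M. Roth: Differentiability of the van der Waals interaction between two atoms. ArXiv:1902.06683 (2019).

\bibitem[AnSi]{AS} I. Anapolitanos, I.M. Sigal: Long-range behavior of the van der Waals force. \textit{Comm. Pure Appl. Math.} \textbf{70}, 1633--1671 (2017).

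\bibitem[BaHaHuVu]{BHHV} J.-M. Barbaroux, M. Hartig, D. Hundertmark, S. Vugalter: Van der Waals-London interaction of atoms with pseudo-relativistic kinetic energy. ArXiv:1902.09222 (2019).

\bibitem[Bl]{Bl} X. Blanc: Geometry optimization for crystals in Thomas-Fermi type theories of solids. \textit{Comm. Partial Differential Equations} \textbf{26}, 651--696 (2001).

\bibitem[BlLB]{BLB} X. Blanc, C. Le Bris: Optimisation de g\'eom\'etrie dans le cadre des th\'eories de type Thomas-Fermi pour les cristaux p\'eriodiques. \textit{C. R. Acad. Sci. Paris S\'er. I} \textbf{329}, 551--556 (1999).

\bibitem[BlLe]{BL} X. Blanc, M. Lewin: The crystallization conjecture: a review. \textit{EMS Surv. Math. Sci.} \textbf{2}, 255--306 (2015).

\bibitem[CoTh]{CT} J.M. Combes, L. Thomas: Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators. \textit{Commun. Math. Phys.} \textbf{34}, 251--270 (1973).

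\bibitem[CoLiYa]{CLY} J.G. Conlon, E.H. Lieb, H.-T. Yau: The $N^{7/5}$ law for charged bosons. \textit{Commun. Math. Phys.} \textbf{116}, 417--448 (1988).

\bibitem[DoWhRu]{DWR} J.F. Dobson, A. White, A. Rubio: Asymptotics of the dispersion interaction: analytic benchmarks for van der Waals energy functionals. \textit{Phys. Rev. Lett.} \textbf{96}, 073201 (2006).

\bibitem[DyLe]{DL} F.J. Dyson, A. Lenard: Stability of matter I, II. \textit{J. Math. Phys.} \textbf{8}, 423--434 (1967) and \textbf{9}, 698--711 (1968).

\bibitem[Fe]{Fe} C. Fefferman: The thermodynamic limit for a crystal. \textit{Commun. Math. Phys.} \textbf{98}, 289--311 (1985).

\bibitem[GrSc]{GS} G.M. Graf, D. Schenker: On the molecular limit of Coulomb gases. \textit{Commun. Math. Phys.} \textbf{174}, 215--227 (1995).

\bibitem[HaLeSo]{HLS} C. Hainzl, M. Lewin, J.P. Solovej: The thermodynamic limit of quantum Coulomb systems. Part II. Applications. \textit{Adv. Math.} \textbf{221}, 488--546 (2009).

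\bibitem[Le1]{Le} M. Lewin: A mountain pass for reacting molecules. \textit{Ann. Henri Poincar\'e} \textbf{5}, 477--521 (2004).

\bibitem[Le2]{Le2} M. Lewin: Geometric methods for nonlinear many-body quantum systems. \textit{J. Funct. Anal.} \textbf{260}, 3535--3595 (2011).

\bibitem[LeLiSe]{LLS} M. Lewin, E.H. Lieb, R. Seiringer: Statistical mechanics of the uniform electron gas. \textit{J. \'Ec. polytech. Math.} \textbf{5}, 79--116 (2018).

\bibitem[Li]{Li} E.H. Lieb: Bound on the maximum negative ionization of atoms and molecules. \textit{Phys. Rev. A} \textbf{29}, 3018--3028 (1984).

\bibitem[LiSe]{LS} E.H. Lieb, R. Seiringer: The Stability of Matter in Quantum Mechanics. \textit{Cambridge University Press} (2010).

\bibitem[LiTh]{LT} E.H. Lieb, W. Thirring: Universal nature of van der Waals forces for Coulomb systems. \textit{Phys. Rev. A} \textbf{34}, 40--46 (1986).

\bibitem[Lo]{Lo} F. London: The general theory of molecular forces. \textit{Trans. Faraday Soc.} \textbf{33}, 8--26 (1937).

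\bibitem[MoSi]{MoS} J.D. Morgan, B. Simon: Behavior of molecular potential energy curves for large nuclear separations. \textit{Int. J. Quantum Chem.} \textbf{17}, 1143--1166 (1980).

\bibitem[Zh]{Zh} G.M. Zhislin: Discussion of the spectrum of Schr\"odinger operators for systems of many particles (in Russian). \textit{Trudy Moskov. Mat. Ob\v s\v c.} \textbf{9}, 81--120 (1960).

\end{thebibliography}
\end{document}
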